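\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Convexity of the entropy and sub-Finsler geometry]{Convexity of the
Entropy and the Failure of the Curvature-Dimension Condition in Sub-Finsler
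Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-abelian Carnot group satisfies no curvature-dimension
condition $\CD(K,N)$ with $N<\infty$, for any horizontal norm and any reference
measure. This settles a conjecture of Magnabosco and Rossi. It follows from a
commutation theorem on tangents of arbitrary $\CD(K,N)$ spaces, which requires
neither a Hilbertian structure nor non-branching geodesics. We also deduce that
unique tangents of $\CD(K,N)$ spaces are almost everywhere normed spaces, and
that groups acting geometrically on $\CD(0,N)$ spaces are virtually abelian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the structure theory of spaces with lower Ricci bounds comes from the
equality case of Bochner's inequality. On a Riemannian manifold with
$\Ric\ge0$, a harmonic function whose gradient has constant length has a
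parallel gradient. For two such functions it follows that
\begin{equation}\label{eq:intro}
[\nabla u_1,\nabla u_2]=0 .
\end{equation}
In this paper we prove a weak form of \eqref{eq:intro} on metric measure spaces
whose infinitesimal norm is arbitrary. We use it to exclude sub-Finsler
geometry from the theory of synthetic Ricci bounds, at small and at large
scales.

\medskip

The \textbf{curvature-dimension condition} $\CD(K,N)$ of Sturm \cite{St} and
Lott \& Villani \cite{LV} holds on every normed space of dimension at most $N$
when $K\le0$. If the Cheeger energy is quadratic, Gigli's splitting theorem
\cite{Gi} leads to Euclidean tangents \cite{GMR} and to rectifiability
\cite{MN}. Without this assumption the isometric splitting theorem is false, and
much less is known. By a theorem of Le Donne \cite{LD}, if tangents are almost
everywhere unique, then they are almost everywhere Carnot groups with a
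sub-Finsler distance. The theorem gives no control on the horizontal norm. One
therefore needs to know which of these groups satisfy a curvature-dimension
condition.

\medskip

In \textbf{sub-Riemannian geometry} the failure of $\CD(K,N)$ is well
understood. It was found by Juillet \cite{Ju09} for the Heisenberg groups.
Ambrosio \& Stefani \cite{AS} treated Carnot groups, and Juillet \cite{Ju21} and
Rizzi \& Stefani \cite{RS} treated general structures.

In \textbf{sub-Finsler geometry}, Magnabosco \& Rossi \cite{MR1} disproved
$\CD(K,N)$ for smooth, strongly convex norms and smooth measures. They
conjectured that it fails on every non-abelian sub-Finsler Carnot group with a
smooth positive measure. For the three-dimensional Heisenberg group this was
shown by Borza \& Tashiro \cite{BT} for $\ell^p$-norms, and by Borza,
Magnabosco, Rossi \& Tashiro \cite{BMRT} for all norms. Three-dimensional
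contact structures are treated in \cite{MR2}. These proofs rest on a precise
description of geodesics, which is not available for a general group and norm.
To our knowledge the conjecture has remained open.

\medskip

Our method shares its Lagrangian-to-Eulerian viewpoint with the work of Erbar, Kuwada \& Sturm \cite{EKS}. They
express the curvature-dimension bound as a \textbf{convexity property of the
Boltzmann entropy}, called $\CD^e(K,N)$. To reach Bochner's inequality, they
compare the tangent-line inequality for the entropy with the first variation of
the Wasserstein distance along the heat flow. The two derivatives match because
the heat flow is linear. We make a similar comparison for a single
Jordan--Kinderlehrer--Otto step \cite{JKO} whose potential is close to a linear
function. The two derivatives then differ by a Taylor remainder of the squared
norm. This remainder is quadratic if the linear function is well chosen.

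A \emph{linear chart} on $(Y,d,m)$ is, roughly, a global Cheeger chart
$\pi:Y\to V$ into a fixed normed space whose coordinate vector fields are
divergence free; see Definition~\ref{def:chart}. Our first result says that
these vector fields commute in the weak sense.

\begin{introtheorem}[Corollary~\ref{cor:tangent}, Theorem~\ref{thm:commute}]
\label{intro:commute}
Let $(Y,d,m)$ be a doubling $\CD(0,\infty)$ space with a linear chart
$\pi:Y\to V$. Then
\[
\int_Y\big(df(v)\,dg(w)-df(w)\,dg(v)\big)\dd m=0
\]
for all $v,w\in V$ and all compactly supported Lipschitz functions $f,g$. Every
$\CD(K,N)$ space with $N<\infty$ has such a tangent at almost every point.
\end{introtheorem}

This gives the conjecture, with no regularity assumption on the measure.

\begin{introtheorem}[Theorem~\ref{thm:carnot}, Corollary~\ref{cor:manifold}]
Let $(M,d)$ be a complete sub-Finsler manifold whose distribution has rank less
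than $\dim M$ on some non-empty open set, for instance a non-abelian Carnot
group with any horizontal norm. Then $(M,d,m)$ does not satisfy $\CD(K,N)$, for
any $K\in\R$, $N\in[1,\infty)$ and any Radon measure $m$ of full support. If $m$
is doubling on bounded sets, it does not satisfy $\CD(K,\infty)$ either.
\end{introtheorem}

The rectifiability statement in the next theorem was obtained in \cite{MR3} for
$n<5$.

\begin{introtheorem}[Theorem~\ref{thm:unique}]
Let $(X,d,m)$ be a $\CD(K,N)$ space, $N<\infty$, with a unique metric tangent at
almost every point. Then this tangent is almost everywhere a normed space. If
the lower and upper $n$-densities of $m$ are almost everywhere positive and
finite, then $(X,d,m)$ is $n$-rectifiable.
\end{introtheorem}

At large scales we recover the theorem of Cheeger \& Gromoll \cite{CG} on
fundamental groups, without a splitting theorem.

\begin{introtheorem}[Theorem~\ref{thm:groups}]
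A group acting properly and cocompactly by isometries on a $\CD(0,N)$ space,
$N<\infty$, contains $\mathbb Z^k$ with finite index for some $k\le N$. This
applies to the fundamental group of every compact reversible Finsler manifold
with $\Ric_N\ge0$.
\end{introtheorem}

For infinitesimally Hilbertian spaces see Mondino \& Wei \cite{MW}. Ohta
\cite{Oh15} proved a diffeomorphic splitting theorem for Finsler manifolds, with
stronger conclusions for Berwald spaces. A Margulis lemma giving virtual
nilpotency on non-branching $\CD(K,N)$ spaces is discussed in \cite{CMS}.

\begin{remark*}
The proofs use only convexity of the entropy and the volume doubling supplied by
the dimension bound. All results therefore also hold under $\CD^*(K,N)$ and
under $\CD^e(K,N)$. Distances are symmetric throughout. We do not prove that a
linear chart is injective, and we do not obtain rectifiability of general
$\CD(K,N)$ spaces.
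\end{remark*}

\textbf{Organization of the article.} Section~\ref{sec:convex} is
finite-dimensional and selects the linear functions around which we perturb.
Section~\ref{sec:charts} introduces linear charts and constructs
measure-preserving translations. Section~\ref{sec:commute} derives the
commutation theorem from convexity of the entropy. The geometric consequences
are drawn in Section~\ref{sec:applications}.

\section{Convex functions and alternating forms}\label{sec:convex}

\subsection{Notation and the smooth setting}

Let $(V,\|\cdot\|)$ be a normed space of dimension $k$. For $\ell\in V^*$ and
$z\in V$ put
\[
H(\ell)=\tfrac12\|\ell\|_*^2,\qquad
L_\ell(z)=\tfrac12\|z\|^2-\ell(z)+H(\ell).
\]
The function $L_\ell$ is convex and non-negative. It vanishes exactly on the
subdifferential $\partial H(\ell)\subset V$. If $v\in\partial H(\ell)$ and
$z\in\partial H(p)$, then $\ell(v)=\|v\|^2=2H(\ell)$ and
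\begin{equation}\label{eq:monotone}
L_\ell(z)\le L_\ell(z)+L_p(v)=(p-\ell)(z-v).
\end{equation}
The gradients of $H$ at its points of differentiability are the non-negative
multiples of the exposed points of the unit ball. By Straszewicz's theorem the
ball is the closed convex hull of these points. In particular the gradients span
$V$.

\begin{definition}
If $H$ is differentiable at $\ell$, with $v=\nabla H(\ell)$, we set
\[
D_\ell(p)=H(\ell+p)-H(\ell)-p(v)\ge0 .
\]
We call such an $\ell$ \emph{$(M,a)$-smooth} if $D_\ell(p)\le M\|p\|_*^2$
whenever $\|p\|_*\le a$.
\end{definition}

By homogeneity, if $\ell$ is $(M,a)$-smooth and $t\in\R\setminus\{0\}$, then
\begin{equation}\label{eq:scaling}
t\ell\text{ is }(M,|t|a)\text{-smooth},\qquad \nabla H(t\ell)=tv,\qquad
L_{t\ell}(tz)=t^2L_\ell(z).
\end{equation}

The following heuristic explains what we need; it is not used in the proofs.
Consider a Carnot group with horizontal layer $V$, left-invariant fields $X_v$,
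and $H$ smooth away from $0$. A linear function $\ell$ of the horizontal
coordinates gives equality in Bochner's inequality. If the inequality holds, its
first variation at $\ell$ must vanish. This forces $[X_v,X_w]=0$ for
$v=\nabla H(\ell)$ and $w$ in the range of $\nabla^2H(\ell)$. For Euclidean
norms an argument of this kind appears in \cite{RS}.

For a polyhedral norm, however, the range of $\nabla^2H(\ell)$ is $\R v$ for
almost every $\ell$, and one learns nothing. We must therefore detect the
singular part of the Hessian from points at which $H$ is smooth on a small
scale.

\subsection{General norms}

Identify $V$ and $V^*$ with $\R^k$ in such a way that the Euclidean norm
satisfies $|p|\le\|p\|_*$. In this subsection, balls and diameters are
Euclidean. We write $\Delta H$ for the distributional Laplacian of $H$, which is
a non-negative Radon measure.

\begin{lemma}\label{lem:touch}
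Let $k\ge2$, $\ell'\in V^*$ and $a>0$.
\begin{itemize}
\item[(i)] If $\lambda>0$ and $\diam\partial H(B_{4a}(\ell'))\le\lambda$, there
is a $(\lambda/a,a)$-smooth point $\ell$ with $|\ell-\ell'|\le a$.
\item[(ii)] $\diam\partial H(B_{4a}(\ell'))\le
C_k\,a^{1-k}\,\Delta H(B_{16a}(\ell'))$.
\end{itemize}
\end{lemma}

\begin{proof}
Subtract from $H$ an affine function supporting it at $\ell'$, and call the
result $h$. Thus $h\ge0$ and $h(\ell')=0$.

(i) On $\overline B_{3a}(\ell')$ we have $h(p)\le\lambda|p-\ell'|$. Let $\ell$
maximize $h(p)-\frac\lambda a|p-\ell'|^2$ on this ball. The maximum is
non-negative, so $|\ell-\ell'|\le a$. Hence on $\overline B_a(\ell)$ the convex
function $H$ lies below a paraboloid with leading term $\frac\lambda a|p|^2$
which touches it at $\ell$. This proves (i).

(ii) The mean $\bar h(r)$ of $h$ over $\partial B_r(\ell')$ is convex in $r$ and
vanishes at $0$. Its left derivative is $c_kr^{1-k}\Delta H(B_r(\ell'))$. Hence
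$\bar h(r)\le c_kr^{2-k}\Delta H(B_r(\ell'))$. Since $h$ is non-negative and
subharmonic, Poisson's formula gives $h\le C_k\bar h(16a)$ on $B_{8a}(\ell')$.
By convexity, the subgradients of $h$ on $B_{4a}(\ell')$ have length at most
$C_k\bar h(16a)/a$.
\end{proof}

\begin{proposition}\label{prop:select}
Let $\omega\ne0$ be an alternating bilinear form on $V$. There are a constant
$C$, positive numbers $a_j,\lambda_j$ with $\lambda_j\to0$, and elements
$\ell_j\in V^*$, $u_j\in V$ such that:
\begin{itemize}
\item[(i)] $\ell_j$ is $(\lambda_j/a_j,a_j)$-smooth, with gradient
$v_j=\nabla H(\ell_j)$;
\item[(ii)] $L_{\ell_j}(v_j+u_j)\le Ca_j\lambda_j$;
\item[(iii)] $v_j\to v$ and $u_j/\lambda_j\to w$, where $\omega(v,w)\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: an integral bound.} Write $\omega(x,y)=\langle\Omega x,y\rangle$
with $\Omega$ skew-symmetric. Let $\eta_a$ be a standard even mollifier
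supported in $B_a(0)$, and put
\[
H_a=H*\eta_a\ge H,\qquad e_a=\Omega\nabla H_a .
\]
The field $e_a$ is divergence free and orthogonal to $\nabla H_a$. Choose a
smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Then $\zeta(H_a)e_a$ is divergence free and supported in the
compact set $E=\{H\le2\}$. Integrating it against the gradient of
$\ell\mapsto\langle\ell,e_a(\ell)\rangle$ gives
\[
\int\zeta(H_a)|e_a|^2\dd\ell
=-\int\zeta(H_a)\langle\ell,\Omega\,\nabla^2H_a\,e_a\rangle\dd\ell
\le C\int_E|\nabla^2H_a\,e_a|\dd\ell .
\]
As $a\to0$, the left side tends to $\int\zeta(H)|\Omega\nabla H|^2\dd\ell$. This
is positive because the gradients of $H$ span $V$. Also
$|\nabla^2H_a\,e_a|\le C\Delta H_a$ on $E$. So along a sequence $a\to0$ the
measures $1_E|\nabla^2H_a\,e_a|\dd\ell$ converge weakly to a measure $\nu\ne0$
with $\nu\le C\Delta H$.

\emph{Step 2: choice of a point.} The set
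$\{\ell:\dim\partial H(\ell)\ge2\}$ is $\cH^{k-1}$-null \cite{AK}. It is
therefore null for $\Delta H$, since $\nabla H\in BV_{\rm loc}$
\cite[Lemma~3.76]{AFP}. By differentiation of measures we find $\ell_0$ with
\[
\dim\partial H(\ell_0)\le1,\qquad
\lim_{r\to0}\frac{\nu(B_r(\ell_0))}{\Delta H(B_r(\ell_0))}>0 .
\]
Fubini's theorem gives
\[
\int_{B_r(\ell_0)}a^{-k}\Delta H(B_{16a}(\ell))\dd\ell
\le |B_{16}|\,\Delta H(B_{r+16a}(\ell_0)).
\]
Take first $r$ small with $\Delta H(\partial B_r(\ell_0))=0$, and then $a$
small. We obtain $c>0$ and sequences $a_j\to0$, $\ell_j'\to\ell_0$ such that
\begin{equation}\label{eq:goodpoint}
|\nabla^2H_{a_j}\,e_{a_j}|(\ell'_j)>c\,a_j^{-k}\,\Delta H(B_{16a_j}(\ell_j')).
\end{equation}
Put $\bar v_j=\nabla H_{a_j}(\ell_j')$ and
$\lambda_j=\diam\partial H(B_{4a_j}(\ell_j'))$. The left side of
\eqref{eq:goodpoint} is the length of the gradient of
$\eta_{a_j}*\omega(\bar v_j,\nabla H)$ at $\ell_j'$. It is at most $C/a_j$ times
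the oscillation of $\omega(\bar v_j,\nabla H)$ on $B_{a_j}(\ell'_j)$. By
Lemma~\ref{lem:touch}(ii) there are $c'>0$ and
$v_j',v_j''\in\partial H(B_{a_j}(\ell'_j))$ with
\begin{equation}\label{eq:osc}
\omega(\bar v_j,v_j'-v_j'')>c'\lambda_j .
\end{equation}
In particular $\lambda_j>0$. After passing to a subsequence, one of the
following two cases occurs.

\emph{Step 3: the case $\lambda_j\to0$.} Take $\ell_j$ from
Lemma~\ref{lem:touch}(i), and let $v_j$ be its gradient. By \eqref{eq:osc}, one
of the vectors $v_j'-v_j$ and $v_j''-v_j$, which we call $u_j$, satisfies
$|\omega(\bar v_j,u_j)|\ge c'\lambda_j/2$. We have $|u_j|\le\lambda_j$ and
$|\bar v_j-v_j|\le\lambda_j$, so (iii) holds along a subsequence. By
\eqref{eq:monotone}, (ii) holds with $C=2$.

\emph{Step 4: the case $\inf_j\lambda_j>0$.} All limit points of
$\bar v_j,v_j',v_j''$ lie in $\partial H(\ell_0)$. By \eqref{eq:osc} and the
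choice of $\ell_0$, this set is a segment $[v,z]$ with $\omega(v,z)\ne0$. Choose
$p_0$ such that $p(v-z)>0$ for all $p\in\overline B_4(p_0)$.

We claim that the sets $S_j=\partial H(B_{4a_j}(\ell_0+a_jp_0))$ shrink to
$\{v\}$. Indeed, suppose that $z_j\in\partial H(\ell_0+a_jp_j)$, with
$p_j\to p\in\overline B_4(p_0)$ and $z_j\to z'$ along a subsequence. Then
$z'\in[v,z]$. Monotonicity of $\partial H$ gives $p(z'-v)\ge0$, and hence
$z'=v$.

Now redefine $\lambda_j=a_j+\diam S_j$, which tends to $0$. Take $\ell_j$ from
Lemma~\ref{lem:touch}(i), applied at $\ell_0+a_jp_0$, and put
$u_j=\lambda_j(z-v_j)$. For large $j$, convexity and \eqref{eq:monotone} give
\[
L_{\ell_j}(v_j+u_j)\le\lambda_jL_{\ell_j}(z)
\le\lambda_j(\ell_0-\ell_j)(z-v_j)\le Ca_j\lambda_j .
\]
Finally, (iii) holds with $w=z-v$.
\end{proof}

\section{Curvature-dimension conditions and linear charts}\label{sec:charts}

\subsection{Curvature-dimension conditions and tangents}

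A metric measure space $(X,d,m)$ is a complete separable metric space with a
locally finite Borel measure of full support. We write $\cP_2(X)$ for the
probability measures with finite second moment and $W_2$ for the Wasserstein
distance. The entropy of $\mu=\rho m$ is $\Ent(\mu)=\int\rho\log\rho\dd m$; it
is $+\infty$ if $\mu$ is not absolutely continuous. The entropy relative to
another measure $\nu$ is denoted by $\Ent(\mu|\nu)$.

The condition $\CD(K,\infty)$ asks that any $\mu_0,\mu_1\in\cP_2(X)$ of finite
entropy be joined by at least one $W_2$-geodesic with
\[
\Ent(\mu_s)\le(1-s)\Ent(\mu_0)+s\Ent(\mu_1)-\tfrac K2s(1-s)W_2(\mu_0,\mu_1)^2 .
\]

\begin{definition}
A metric measure space is \emph{admissible} if it satisfies $\CD(K,\infty)$ for
some $K\in\R$ and its measure is doubling on bounded sets. A \emph{doubling
$\CD(0,\infty)$ space} is one with $K=0$ and a single doubling constant for all
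balls.
\end{definition}

We use the following known facts.
\begin{itemize}
\item[(F1)] For $1\le N<\infty$, each of $\CD(K,N)$, $\CD^*(K,N)$ and
$\CD^e(K,N)$ implies admissibility. For $K=0$, the Brunn--Minkowski inequality
gives $m(B_{sR}(x))\ge s^Nm(B_R(x))$ for $0<s\le1$. See \cite{St,BS} and
\cite[Section~3.1]{EKS}.
\item[(F2)] Admissible spaces are proper and geodesic. They support a local
$(1,1)$-Poincar\'e inequality \cite{Ra}. On a doubling $\CD(0,\infty)$ space its
constant depends only on the doubling constant.
\item[(F3)] A \emph{tangent} at $x$ is a pointed measured Gromov--Hausdorff
limit of $(X,d/r_j,c_jm,x)$, where $r_j\to0$ and the $c_j$ are normalizing
constants. Tangents of admissible spaces exist, and they are doubling
$\CD(0,\infty)$ spaces by the stability theorem of \cite{GMS}. If $X$ is a
doubling $\CD(0,\infty)$ space, the same holds for $r_j\to\infty$, and the
doubling constant is preserved in both limits.
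\item[(F4)] If $X$ is admissible, then for $m$-a.e.\ $x$, every tangent at any
point of a tangent at $x$ is again a tangent at $x$
\cite[Theorem~3.2]{GMR}.
\end{itemize}

\subsection{Calculus and blow-up}

We write $|\nabla f|(y)=\limsup_{x\to y}|f(x)-f(y)|/d(x,y)$, and $\Lip_c(Y)$ for
the compactly supported Lipschitz functions.

\begin{definition}\label{def:chart}
Let $V$ be a finite-dimensional normed space. Let $\pi:Y\to V$ be a
$1$-Lipschitz map such that $|\nabla(\ell\circ\pi)|=\|\ell\|_*$ holds $m$-a.e.\
for every $\ell\in V^*$.

We call $\pi$ a \emph{harmonic projection} if for all $\ell\in V^*$ and
$f\in\Lip_c(Y)$
\[
\int\big(|\nabla(\ell\circ\pi+f)|^2-\|\ell\|_*^2\big)\dd m\ge0 .
\]
We call $\pi$ a \emph{linear chart} if the following two conditions hold.
\begin{itemize}
\item[(L1)] For every Lipschitz function $f$ and $m$-a.e.\ $y$ there is
$df_y\in V^*$ with
\[
f(x)-f(y)=df_y(\pi(x)-\pi(y))+o(d(x,y))\qquad\text{as }x\to y.
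\]
\item[(L2)] $\int df(v)\dd m=0$ for all $f\in\Lip_c(Y)$ and $v\in V$.
\end{itemize}
The \emph{dimension} of $\pi$ is $\dim V$.
\end{definition}

By continuity in $\ell$, the identity $|\nabla(\ell\circ\pi)|=\|\ell\|_*$ holds
for all $\ell$ outside a single null set. So in a linear chart the differential
$df$ is a.e.\ unique. It is measurable, it is linear in $f$, it obeys the
Leibniz rule, and $|\nabla f|=\|df\|_*$ a.e. The remainder
\begin{equation}\label{eq:remainder}
\theta_f(y,r)=\sup_{0<d(x,y)\le r}
\frac{|f(x)-f(y)-df_y(\pi(x)-\pi(y))|}{d(x,y)}
\end{equation}
is at most $2\Lip(f)$ and tends to $0$ as $r\to0$, for a.e.\ $y$.

We need Cheeger's blow-up theorem in the following form.

\begin{theorem}[\cite{Ch}]\label{thm:cheeger}
Let $X$ be admissible and let $\phi:X\to\R^k$ be Lipschitz. Suppose that the
seminorm $\ell\mapsto|\nabla(\ell\circ\phi)|(x)$ is a norm for all $x$ in a set
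$U$ of positive measure.
\begin{itemize}
\item[(i)] For a.e.\ $x\in U$, every limit $\pi:Y\to\R^k$ of the maps
$(\phi-\phi(x))/r_j$ on a tangent $Y$ at $x$ is a harmonic projection. Here
$\R^k$ is normed so that $\|\ell\|_*=|\nabla(\ell\circ\phi)|(x)$.
\item[(ii)] If $X$ is a doubling $\CD(0,\infty)$ space, then $k$ is bounded in
terms of the doubling constant.
\end{itemize}
\end{theorem}

In view of (F2), part (i) follows from \cite[Theorems~3.7, 6.1 and 10.2]{Ch},
applied to $\ell\circ\phi$ for rational $\ell$, and from continuity in $\ell$.
Part (ii) is the dimension bound of \cite[Section~4]{Ch}.

\begin{proposition}\label{prop:iterate}
Let $\pi$ be a harmonic projection of dimension $k\ge0$ on a doubling
$\CD(0,\infty)$ space $Y$. Then either $\pi$ is a linear chart, or some iterated
tangent of $Y$ has a linear chart of dimension greater than $k$.
\end{proposition}

\begin{proof}
Suppose that (L1) holds. For $f\in\Lip_c(Y)$ and $s\in\R$, harmonicity gives
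\[
\int\big(H(\ell+s\,df)-H(\ell)\big)\dd m\ge0 .
\]
If $H$ is differentiable at $\ell$, differentiation at $s=0$ gives (L2) for
$v=\nabla H(\ell)$. These vectors span $V$, so $\pi$ is a linear chart.

Suppose instead that (L1) fails for some $f$ on a set of positive measure. At
a.e.\ point of this set, $(s,\ell)\mapsto|\nabla(sf+\ell\circ\pi)|$ is a norm.
Theorem~\ref{thm:cheeger}(i), applied to $(f,\pi)$, gives a harmonic projection
of dimension $k+1$ on a tangent of $Y$. We repeat the argument there. By (F3)
and Theorem~\ref{thm:cheeger}(ii), the process stops after finitely many steps.
\end{proof}

Starting from $V=\{0\}$ and using (F4), we obtain the second assertion of
Theorem~\ref{intro:commute}.

\begin{corollary}\label{cor:tangent}
At almost every point, an admissible space has a tangent which is a doubling
$\CD(0,\infty)$ space with a linear chart.
\end{corollary}

\subsection{Translations}

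From here to the end of Section~\ref{sec:commute}, $(Y,d,m)$ is a doubling
$\CD(0,\infty)$ space with a linear chart $\pi:Y\to V$ and a base point $o$.
Doubling implies polynomial volume growth.

\begin{definition}
A \emph{translation by $z\in V$} is a measure $q$ on $Y\times Y$ which has both
marginals equal to $m$ and is concentrated on the closed set
\[
\Gamma_z=\{(y,x):\ \pi(x)-\pi(y)=z,\ d(y,x)\le\|z\|\}.
\]
For $\mu=\rho m$ we denote by $q_*\mu$ the second marginal of $\rho(y)\,q$.
\end{definition}

If $\mu\in\cP_2(Y)$ is absolutely continuous, then
\begin{equation}\label{eq:jensen}
W_2(\mu,q_*\mu)\le\|z\|,\qquad \Ent(q_*\mu)\le\Ent(\mu).
\end{equation}
The second inequality is Jensen's. For $\ell\in V^*$ we introduce the cost
\[
c_\ell(y,x)=\tfrac12d(y,x)^2-\ell(\pi(x)-\pi(y))+H(\ell).
\]
Since $\pi$ is $1$-Lipschitz, $c_\ell(y,x)\ge L_\ell(\pi(x)-\pi(y))\ge0$, and
$c_\ell=L_\ell(z)$ on $\Gamma_z$. If $v=\nabla H(\ell)$ exists, then
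$\{c_\ell=0\}=\Gamma_v$.

\begin{lemma}\label{lem:translation}
A translation by $z$ exists for every $z\in V$. In particular, for all $y\in Y$
and $z\in V$ there is $x\in Y$ with $(y,x)\in\Gamma_z$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $v=\nabla H(\ell)$ and let $A\subset Y$ be compact. We show
that
\begin{equation}\label{eq:hall}
m(\Gamma_v(A))\ge m(A),\qquad
\Gamma_v(A)=\{x:(y,x)\in\Gamma_v\text{ for some }y\in A\}.
\end{equation}
For a bounded Lipschitz function $g$ and $0<t\le1$ put
\[
g_t(x)=\inf_y\Big[g(y)+\frac{d(y,x)^2}{2t}-\ell(\pi(x)-\pi(y))+tH(\ell)\Big],
\qquad g_0=g.
\]
Then $g_t+\ell\circ\pi-tH(\ell)$ is the Hopf--Lax evolution of
$g+\ell\circ\pi$. It is Lipschitz in $(t,x)$, and it is a subsolution of the
Hamilton--Jacobi equation \cite[Section~3]{AGS}. Hence almost everywhere
\begin{equation}\label{eq:HJ}
\partial_tg_t\le H(\ell)-H(\ell+dg_t)\le-dg_t(v).
\end{equation}

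First take $g=0$, so that $0\le g_t\le H(\ell)$. Multiply \eqref{eq:HJ} by
$\psi=e^{-d(o,\cdot)}$ and integrate by parts, using (L2) and a cut-off. This
gives $\frac{\mathrm d}{\mathrm dt}\int g_t\psi\dd m\le\|v\|\int g_t\psi\dd m$.
Hence $g_t\equiv0$.

Next take $g=-(\eps-\dist(\cdot,A))_+$. By the previous case
$-\eps\le g_t\le0$, and the functions $g_t$ vanish outside a fixed ball. By
\eqref{eq:HJ} and (L2),
\[
\int g_1\dd m\le\int g\dd m\le-\eps\,m(A).
\]
So $\{g_1<0\}$ has measure at least $m(A)$. It is contained in
\[
\{x:\ c_\ell(y,x)\le\eps\text{ for some $y$ with }\dist(y,A)\le\eps\}.
\]
These compact sets decrease to $\Gamma_v(A)$ as $\eps\to0$, which proves
\eqref{eq:hall}.

\emph{Step 2.} We now use the classical separation argument for couplings,
cf.\ \cite{Str}. Let $B=\overline B_R(o)$ and $B'=\overline B_{R+\|v\|}(o)$. We
claim that some non-negative measure on $\Gamma_v\cap(B'\times B')$ has both
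marginals between $m|_B$ and $m|_{B'}$.

The pairs of marginals of non-negative measures on this compact set form a
weak$^*$ closed convex cone. The pairs of measures obeying the two bounds form a
weak$^*$ compact convex set. If these sets were disjoint, there would be
$\alpha,\beta\in C(B')$ with $\alpha(y)+\beta(x)\ge0$ on
$\Gamma_v\cap(B'\times B')$ and
\[
\int_{B'}(\alpha_++\beta_+)\dd m<\int_B(\alpha_-+\beta_-)\dd m .
\]
But $\Gamma_v(B\cap\{\alpha\le-s\})\subset B'\cap\{\beta\ge s\}$ for $s>0$. So
\eqref{eq:hall} gives $\int_B\alpha_-\dd m\le\int_{B'}\beta_+\dd m$. The same
argument for $-v$ gives $\int_B\beta_-\dd m\le\int_{B'}\alpha_+\dd m$. This
contradiction proves the claim.

Now take a vague limit as $R\to\infty$. The marginals pass to the limit, because
$Y$ is proper and $d$ is bounded on $\Gamma_v$. We obtain a translation by $v$.

\emph{Step 3.} By Straszewicz's theorem, any $z\in V$ is a limit of finite sums
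$\sum v_i$ of gradients of $H$ with $\sum\|v_i\|\le\|z\|$. Compose translations
by the $v_i$, gluing them along their common marginal $m$. A vague limit of the
resulting couplings is a translation by $z$. The last assertion follows because
$m$ has full support and $Y$ is proper.
\end{proof}

\section{From convexity of the entropy to commutation}\label{sec:commute}

\subsection{One step of the minimizing movement scheme}

The next lemma takes the place of Bochner's inequality.

\begin{lemma}\label{lem:jko}
Let $v=\nabla H(\ell)$, let $g:Y\to\R$ be Lipschitz and let $\eps>0$. Let
$\mu_1\in\cP_2(Y)$ have finite entropy, and put $F=\ell\circ\pi+g$. Then
\[
J(\mu)=\int F\dd\mu+\tfrac12W_2(\mu,\mu_1)^2+\eps\Ent(\mu)
\]
has a minimizer $\mu_0\in\cP_2(Y)$, and
\begin{equation}\label{eq:jko}
\Ent(\mu_0)\le\Ent(\mu_1)+\frac1\eps\int D_\ell(dg)\dd\mu_0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Ent(\mu)=\Ent(\mu|e^{-d(o,\cdot)}m)-\int d(o,\cdot)\dd\mu$, and
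$e^{-d(o,\cdot)}m$ is a finite measure. Since $F$ grows at most linearly, the
sublevel sets of $J$ have bounded second moments and are weakly compact. So a
minimizer $\mu_0$ exists, and it has finite entropy. Put
$W=W_2(\mu_0,\mu_1)$. We compare $\mu_0$ with two families of competitors.

First let $(\mu_s)$ be a geodesic from $\mu_0$ to $\mu_1$ given by
$\CD(0,\infty)$. Represent it by a measure on the geodesics of $Y$. Since
$|\nabla F|$ is an upper gradient, Young's inequality gives
\[
\int F\dd\mu_s-\int F\dd\mu_0
\le\int_0^s\Big(\int H(dF)\dd\mu_r+\tfrac12W^2\Big)\dd r .
\]
The measures $\mu_r$ have bounded entropies and second moments. Hence their
densities converge weakly in $L^1(m)$ as $r\to0$, and
$\int H(dF)\dd\mu_r\to\int H(dF)\dd\mu_0$. Also $W_2(\mu_s,\mu_1)=(1-s)W$.
Divide $J(\mu_s)-J(\mu_0)\ge0$ by $s$, use the convexity inequality for the
entropy, and let $s\to0$. We obtain
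\begin{equation}\label{eq:var1}
\eps\big(\Ent(\mu_1)-\Ent(\mu_0)\big)\ge\tfrac12W^2-\int H(dF)\dd\mu_0 .
\end{equation}

Next let $q^s$ be a translation by $-sv$, and put $\mu^s=q^s_*\mu_0$. By (L1)
and dominated convergence,
\[
\int F\dd\mu^s=\int F\dd\mu_0-s\int dF(v)\dd\mu_0+o(s).
\]
Thus $J(\mu^s)\ge J(\mu_0)$ and \eqref{eq:jensen} give
\[
\int dF(v)\dd\mu_0\le W\|v\|\le\tfrac12W^2+H(\ell).
\]
Since $dF(v)=2H(\ell)+dg(v)$, this says that
$\frac12W^2\ge H(\ell)+\int dg(v)\dd\mu_0$. Inserting this into \eqref{eq:var1}
proves \eqref{eq:jko}.
\end{proof}

We apply the lemma to Gibbs measures. Denote the optimal transport cost for
$c_\ell$ by
\[
\mathcal C_\ell(\mu,\mu_1)=\tfrac12W_2(\mu,\mu_1)^2
+\int\ell\circ\pi\dd(\mu-\mu_1)+H(\ell)\ge0 .
\]

\begin{corollary}\label{cor:gibbs}
Let $v=\nabla H(\ell)$ and let $q^0$ be a translation by $v$. Let $\phi$ be a
Lipschitz function such that $\phi-d(o,\cdot)$ is bounded and $\nu=e^{-\phi}m$
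is a probability measure. Suppose that $\eps,\delta>0$ and
$D_\ell(2\eps\,d\phi)\le\eps\delta$ a.e. Then for all $\mu\in\cP_2(Y)$,
\begin{equation}\label{eq:gibbs}
\int\phi\dd\nu-\int\phi\dd\mu
\le\Ent(\mu|\nu)+\frac1\eps\,\mathcal C_\ell(\mu,q^0_*\nu)+\delta .
\end{equation}
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:jko} with $g=2\eps\phi$ and $\mu_1=q^0_*\nu$. Recall that
$\Ent(\mu|\nu)=\Ent(\mu)+\int\phi\dd\mu$. Up to an additive constant, $J/\eps$
is therefore equal to
\[
\tilde J(\mu)=\int\phi\dd\mu+\Ent(\mu|\nu)+\frac1\eps\,\mathcal C_\ell(\mu,\mu_1).
\]
By \eqref{eq:jko} and \eqref{eq:jensen}, the minimizer satisfies
$\Ent(\mu_0)\le\Ent(\nu)+\delta$. Hence
\[
\tilde J(\mu)\ge\tilde J(\mu_0)\ge2\Ent(\mu_0|\nu)-\Ent(\mu_0)
\ge-\Ent(\nu)-\delta=\int\phi\dd\nu-\delta .\qedhere
\]
\end{proof}

\subsection{Stability of translations}

We now show that a translation of cost $\eps$ stays within distance of order
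$\sqrt\eps$ of a translation of cost zero. For comparison, in the sub-Riemannian
Heisenberg group this distance is of order $\eps^{1/4}$.

\begin{proposition}\label{prop:stable}
Let $\ell$ be $(M,a)$-smooth with gradient $v$, let $\eps>0$, and let
$L_\ell(z)\le\eps$. Let $\kappa$ be a measure on triples $(y_0,y,x)\in Y^3$
whose $(y_0,x)$-marginal is a translation by $v$ and whose $(y,x)$-marginal is a
translation by $z$. Then for every ball $B$ and every $r$ with
$10\eps/a\le r\le1$,
\begin{equation}\label{eq:tail}
\kappa\big(\{y_0,y\in B,\ d(y_0,y)\ge3r\}\big)\le C_B\,\frac{M\eps}{r^2}.
\end{equation}
The constant $C_B$ depends only on $(Y,d,m)$ and $B$.
\end{proposition}

\begin{proof}
Let $Z$ be a maximal $r$-separated subset of $B$. For $S\subset Z$ put
\[
\phi=\dist(\cdot,B)+4\min\Big\{1,\Big(\frac{\dist(\cdot,S)}r-1\Big)_+\Big\}+b_S ,
\]
where $\dist(\cdot,\emptyset)=\infty$ and the constant $b_S$ makes
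$\nu=e^{-\phi}m$ a probability measure. Then $\Lip(\phi)\le5/r$, so
Corollary~\ref{cor:gibbs} applies with $\delta=100M\eps/r^2$. On $B$ we have
$e^{-\phi}\ge c_B>0$, with $c_B$ independent of $S$ and $r$.

Consider the probability measure $P=e^{-\phi(y_0)}\kappa$ and the event
\[
A_S=\{\phi(y)\le\phi(y_0)-4\}.
\]
Under $P$, the point $y_0$ has law $\nu$. The point $x$ has law $q^0_*\nu$,
where $q^0$ is the $(y_0,x)$-marginal of $\kappa$. Let $\mu$ be the law of the
point which equals $y$ on $A_S$ and $y_0$ elsewhere. Then
\[
\int\phi\dd\nu-\int\phi\dd\mu\ge4P(A_S),\qquad
\mathcal C_\ell(\mu,q^0_*\nu)\le\eps P(A_S).
\]
Let $\alpha\nu$ and $\beta\nu$ be the images of $P|_{A_S}$ under $y_0$ and $y$.
Clearly $\alpha\le1$. We also have $\beta\le1$, because
$e^{-\phi(y_0)}\le e^{-\phi(y)}$ on $A_S$ and the $y$-marginal of $\kappa$ is
$m$. Since $\mu=(1-\alpha+\beta)\nu$,
\[
\Ent(\mu|\nu)\le\int(\beta-\alpha)^2\dd\nu\le\int(\alpha+\beta)\dd\nu=2P(A_S).
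\]
Now \eqref{eq:gibbs} gives $4P(A_S)\le3P(A_S)+\delta$. Consequently
\begin{equation}\label{eq:AS}
\kappa(A_S\cap\{y_0\in B\})\le\delta/c_B .
\end{equation}

Choose $S$ uniformly at random among the subsets of $Z$. Let $y_0,y\in B$ with
$d(y_0,y)\ge3r$. Some point of $Z$ lies in $B_r(y)$, and hence outside
$B_{2r}(y_0)$. By doubling, $B_{2r}(y_0)$ contains at most $n_0$ points of $Z$,
where $n_0$ depends only on $Y$. So with probability at least $2^{-n_0-1}$ the
set $S$ meets $B_r(y)$ and misses $B_{2r}(y_0)$. In that case
$\phi(y)=\phi(y_0)-4$. Averaging \eqref{eq:AS} over $S$ proves \eqref{eq:tail}.
\end{proof}

\subsection{The commutation theorem}

\begin{theorem}\label{thm:commute}
For all $f,g\in\Lip_c(Y)$, the alternating form
\[
\omega(v,w)=\int\big(df(v)\,dg(w)-df(w)\,dg(v)\big)\dd m
\]
vanishes identically on $V$.
\end{theorem}

\begin{proof}
Suppose that $\omega\ne0$, and take $\ell_j,v_j,u_j,a_j,\lambda_j,v,w$ from
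Proposition~\ref{prop:select}. Fix $t\in(0,1]$. Let $q_j^0$ and $q_j$ be
translations by $tv_j$ and $t(v_j+u_j)$. Let $B$ be a ball containing the
$R$-neighbourhood of the supports of $f$ and $g$, where
$R>\sup_j(\|v_j\|+\|u_j\|)$. We compute
\[
I_j=\int f(y)g(x)\dd q_j-\int f(y)g(x)\dd q_j^0
\]
in two ways as $j\to\infty$.

Glue $q_j^0$ and $q_j$ along their second marginals. This gives a measure
$\kappa_j$ on triples $(y_0,y,x)$, for which $\pi(y)-\pi(y_0)=-tu_j$ a.e. With
$\varrho=d(y_0,y)$ and the notation \eqref{eq:remainder}, we have
\[
\Big|I_j+t\int df_y(u_j)\,g(x)\dd q_j^0\Big|
\le\|g\|_\infty\int_{\{y_0,y\in B\}}\varrho\,\theta_f(y_0,\varrho)\dd\kappa_j .
\]
By \eqref{eq:scaling}, Proposition~\ref{prop:stable} applies to $t\ell_j$ with
$M=\lambda_j/a_j$, $a=ta_j$ and $\eps=Ct^2a_j\lambda_j$. Since $B$ is bounded,
it gives a constant $C'$, independent of $j$, such that
\[
\kappa_j(\{y_0,y\in B,\ \varrho\ge r\})\le C'\lambda_j^2/r^2
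\qquad\text{for all }r\ge C'\lambda_j .
\]
Let $\Lambda\ge C'$ and split the integral at $\varrho=\Lambda\lambda_j$. The
$y_0$-marginal of $\kappa_j$ is $m$, so
\[
\frac1{\lambda_j}\int_{\{y_0,y\in B\}}\varrho\,\theta_f(y_0,\varrho)\dd\kappa_j
\le\Lambda\int_B\theta_f(\cdot,\Lambda\lambda_j)\dd m+\frac{4C'\Lip(f)}\Lambda .
\]
Let $j\to\infty$ and then $\Lambda\to\infty$. We find
\begin{equation}\label{eq:first}
I_j=-t\int df_y(u_j)\,g(x)\dd q_j^0+o(\lambda_j).
\end{equation}

The transposes of $q_j^0$ and $q_j$ are translations by the opposite vectors.
Applying the same argument to them and to $-t\ell_j$, with $f$ and $g$
exchanged, gives
\begin{equation}\label{eq:second}
I_j=t\int f(y)\,dg_x(u_j)\dd q_j^0+o(\lambda_j).
\end{equation}
Subtract \eqref{eq:first} from \eqref{eq:second} and divide by $t\lambda_j$.
Since $u_j/\lambda_j\to w$, we get
\[
T_j:=\int\big(df_y(w)\,g(x)+f(y)\,dg_x(w)\big)\dd q_j^0\longrightarrow0 .
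\]

By (L2), $\int d(fg)(w)\dd m=0$. Both marginals of $q_j^0$ are $m$, and
therefore
\[
T_j=\int\Big(df_y(w)\big(g(x)-g(y)\big)+\big(f(y)-f(x)\big)dg_x(w)\Big)\dd q_j^0 .
\]
Expand $g$ at $y$ and $f$ at $x$, using $\pi(x)-\pi(y)=tv_j$ and
$d(x,y)\le Rt$. This yields
\[
|T_j+t\,\omega(v_j,w)|\le C''t\int_B(\theta_f+\theta_g)(\cdot,Rt)\dd m ,
\]
with $C''$ independent of $j$ and $t$. Let $j\to\infty$, divide by $t$, and let
$t\to0$. We obtain $\omega(v,w)=0$, which contradicts
Proposition~\ref{prop:select}(iii).
\end{proof}

\section{Geometric consequences}\label{sec:applications}

\subsection{Carnot groups and sub-Finsler manifolds}

A Carnot group $G$ is a simply connected nilpotent Lie group whose Lie algebra
is graded and generated by its first layer $V$. A norm on $V$ defines a
left-invariant length distance $d$, for which the dilations are similarities. We
call $(G,d)$ a \emph{sub-Finsler Carnot group}, and write $X_v$ for the
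left-invariant vector field of $v\in V$.

\begin{theorem}\label{thm:carnot}
Let $(G,d)$ be a sub-Finsler Carnot group. If $(G,d,m)$ is admissible for some
measure $m$, then $G$ is abelian.
\end{theorem}

\begin{proof}
Let $\pi:G\to G/[G,G]\cong V$ be the quotient map. It is $1$-Lipschitz, and
$|\nabla(\ell\circ\pi)|=\|\ell\|_*$ everywhere. Left translations and dilations
identify every blow-up of $(G,d,\pi)$ with $(G,d,\pi)$ itself. By
Theorem~\ref{thm:cheeger}(i) and (F3), there is therefore a measure $m'$ such
that $(G,d,m')$ is a doubling $\CD(0,\infty)$ space on which $\pi$ is a harmonic
projection.

We claim that $\pi$ is a linear chart for $m'$. Otherwise,
Proposition~\ref{prop:iterate} gives another measure on $(G,d)$ and a linear
chart $\pi':G\to V'$ for it, with $\dim V'>\dim V$. By Pansu's theorem
\cite{Pa89}, there is a point at which the blow-ups of $\pi'$ converge locally
uniformly to a homomorphism $G\to V'$. By Lemma~\ref{lem:translation}, each
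rescaling of $\pi'$ maps the closed unit ball onto the closed unit ball of $V'$.
So the homomorphism is surjective. But it factors through $G/[G,G]\cong V$, a
contradiction.

For $f\in C_c^\infty(G)$ we have $df(v)=X_vf$. Theorem~\ref{thm:commute} and
integration by parts, which is allowed by (L2), give
\[
0=\int(X_vf\,X_wg-X_wf\,X_vg)\dd m'=\int g\,[X_v,X_w]f\dd m'
\]
for all $f,g\in C^\infty_c(G)$. Since $m'$ has full support, $[X_v,X_w]=0$ for
all $v,w\in V$.
\end{proof}

A \emph{sub-Finsler manifold} is a connected manifold $M$ with smooth
bracket-generating vector fields $X_1,\dots,X_l$ and norms $\|\cdot\|_x$ on
$\R^l$ which depend continuously on $x\in M$. The distance between two points is
the infimum of $\int\|u(t)\|_{\gamma(t)}\dd t$ over the curves with
$\dot\gamma=\sum u_iX_i(\gamma)$ that join them.

A point is \emph{regular} if, for each $s$, the span of the brackets of length
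at most $s$ has constant dimension near it. Regular points form an open dense
set. The metric tangent at a regular point $x$ is a sub-Finsler Carnot group of
dimension $\dim M$, whose first layer is the span of the $X_i(x)$
\cite{Be,ALN}.

\begin{corollary}\label{cor:manifold}
Let $(M,d)$ be a complete sub-Finsler manifold. Suppose that the $X_i$ span a
proper subspace of $T_xM$ for all $x$ in some non-empty open set. Then $(M,d,m)$
is not admissible for any measure $m$.
\end{corollary}

\begin{proof}
The open set contains a regular point, and the metric tangent there is a
non-abelian Carnot group. If $(M,d,m)$ were admissible, this group would carry
an admissible measure by (F3). This contradicts Theorem~\ref{thm:carnot}.
\end{proof}

\subsection{Spaces with unique tangents}

We use two known results, both of a local nature.

Le Donne \cite{LD} proved that if a geodesic space with a doubling measure has a
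unique metric tangent almost everywhere, then this tangent is almost everywhere
a sub-Finsler Carnot group.

Bate \cite{Ba} proved that a Borel set $E$ of finite $\cH^n$-measure in a
complete metric space is $n$-rectifiable under the following condition. At
$\cH^n$-a.e.\ $x\in E$, the lower $n$-density of $E$ is positive, and all
tangents of $\cH^n|_E$ are supported on bi-Lipschitz copies of $\R^n$, with a
constant depending only on $x$.

\begin{theorem}\label{thm:unique}
Let $(X,d,m)$ be admissible, with a unique metric tangent at $m$-a.e.\ point.
Then this tangent is a normed space at $m$-a.e.\ point. Suppose moreover that
for some $n$
\[
0<\liminf_{r\to0}\frac{m(B_r(x))}{r^n}\le\limsup_{r\to0}\frac{m(B_r(x))}{r^n}<\infty
\qquad\text{for $m$-a.e.\ }x .
\]
Then $n$ is an integer, and $m$-almost all of $X$ is covered by countably many
Lipschitz images of subsets of $\R^n$.
\end{theorem}

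\begin{proof}
An abelian sub-Finsler Carnot group is a normed space. So the first assertion
follows from Le Donne's theorem, (F3) and Theorem~\ref{thm:carnot}.

For the second, fix $o\in X$. Almost all of $X$ is covered by the sets
\[
E_i=\{x\in B_i(o):\ r^n/i\le m(B_r(x))\le i\,r^n\text{ for }0<r<1/i\}.
\]
On $E_i$ the measures $m$ and $\cH^n$ are comparable. By doubling, almost every
$x\in E_i$ is a point of $m$-density one of $E_i$. At such a point $E_i$ has
positive lower $n$-density. Moreover, every tangent of $\cH^n|_{E_i}$ at $x$ is
an Ahlfors $n$-regular measure supported on the whole metric tangent of $X$.
Hence the normed tangent has dimension $n$, and Bate's theorem applies to $E_i$.
\end{proof}

\subsection{Groups acting on $\CD(0,N)$ spaces}

\begin{theorem}\label{thm:groups}
Let $(X,d,m)$ satisfy $\CD(0,N)$ or $\CD^e(0,N)$ with $1\le N<\infty$. Let a
discrete group $\Gamma$ act properly and cocompactly on $X$ by isometries. Then
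$\Gamma$ contains $\mathbb Z^k$ with finite index, for some $k\le N$.
\end{theorem}

\begin{proof}
The group $\Gamma$ is finitely generated and quasi-isometric to $X$. By (F1), a
$1$-separated subset of a ball of radius $R\ge1$ has at most $CR^N$ points. So
$\Gamma$ has polynomial growth of degree at most $N$. By Gromov's theorem
\cite{Gr}, it has a torsion-free nilpotent subgroup $\Gamma_0$ of finite index.

Fix $o\in X$. Since $X$ is geodesic and the action is cocompact, the
left-invariant distance $d(\gamma o,\gamma'o)$ on $\Gamma_0$ is asymptotically
geodesic. By Pansu's theorem \cite{Pa83}, see also \cite{Br}, the spaces
$(X,d/R,o)$ converge as $R\to\infty$ to a sub-Finsler Carnot group $G$. Its Lie
algebra is the graded algebra associated with the Malcev Lie algebra of
$\Gamma_0$.

By (F3), $G$ carries an admissible measure. So $G$ is abelian by
Theorem~\ref{thm:carnot}. Hence the Malcev Lie algebra is abelian and
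$\Gamma_0\cong\mathbb Z^k$. The growth bound gives $k\le N$.
\end{proof}

The universal cover of a compact reversible Finsler manifold with $\Ric_N\ge0$
satisfies $\CD(0,N)$, by Ohta \cite{Oh09}. Theorem~\ref{thm:groups} therefore
applies to the fundamental group of every such manifold.

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded
variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, Calculus and heat flow in
metric measure spaces and applications to spaces with Ricci bounds from below,
\emph{Invent. Math.} 195 (2014).

\bibitem{AS} L.~Ambrosio, G.~Stefani, Heat and entropy flows in Carnot groups,
\emph{Rev. Mat. Iberoam.} 36 (2020).

\bibitem{AK} R.~D.~Anderson, V.~L.~Klee, Convex functions and upper
semi-continuous collections, \emph{Duke Math. J.} 19 (1952).

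\bibitem{ALN} G.~Antonelli, E.~Le Donne, S.~Nicolussi Golo, Lipschitz
Carnot--Carath\'eodory structures and their limits, \emph{J. Dyn. Control Syst.}
29 (2023).

\bibitem{BS} K.~Bacher, K.-T.~Sturm, Localization and tensorization properties
of the curvature-dimension condition for metric measure spaces, \emph{J. Funct.
Anal.} 259 (2010).

\bibitem{Ba} D.~Bate, Characterising rectifiable metric spaces using tangent
spaces, \emph{Invent. Math.} 230 (2022).

\bibitem{Be} A.~Bella\"iche, The tangent space in sub-Riemannian geometry, in
\emph{Sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{BMRT} S.~Borza, M.~Magnabosco, T.~Rossi, K.~Tashiro, Measure
contraction property and curvature-dimension condition on sub-Finsler Heisenberg
groups, arXiv preprint, 2024.

\bibitem{BT} S.~Borza, K.~Tashiro, Measure contraction property, curvature
exponent and geodesic dimension of sub-Finsler $\ell^p$-Heisenberg groups, arXiv
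preprint, 2023.

\bibitem{Br} E.~Breuillard, Geometry of locally compact groups of polynomial
growth and shape of large balls, \emph{Groups Geom. Dyn.} 8 (2014).

\bibitem{Ch} J.~Cheeger, Differentiability of Lipschitz functions on metric
measure spaces, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{CG} J.~Cheeger, D.~Gromoll, The splitting theorem for manifolds of
nonnegative Ricci curvature, \emph{J. Differential Geom.} 6 (1971).

\bibitem{CMS} A.~Cucinotta, M.~Magnabosco, D.~Semola, New topological
restrictions for spaces with nonnegative Ricci curvature, arXiv:2601.14231.

\bibitem{EKS} M.~Erbar, K.~Kuwada, K.-T.~Sturm, On the equivalence of the
entropic curvature-dimension condition and Bochner's inequality on metric
measure spaces, \emph{Invent. Math.} 201 (2015); arXiv:1303.4382.

\bibitem{Gi} N.~Gigli, The splitting theorem in non-smooth context,
arXiv:1302.5555.

\bibitem{GMR} N.~Gigli, A.~Mondino, T.~Rajala, Euclidean spaces as weak tangents
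of infinitesimally Hilbertian metric measure spaces with Ricci curvature bounded
below, \emph{J. Reine Angew. Math.} 705 (2015).

\bibitem{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e, Convergence of pointed
non-compact metric measure spaces and stability of Ricci curvature bounds and
heat flows, \emph{Proc. Lond. Math. Soc.} 111 (2015).

\bibitem{Gr} M.~Gromov, Groups of polynomial growth and expanding maps,
\emph{Publ. Math. IH\'ES} 53 (1981).

\bibitem{JKO} R.~Jordan, D.~Kinderlehrer, F.~Otto, The variational formulation
of the Fokker--Planck equation, \emph{SIAM J. Math. Anal.} 29 (1998).

\bibitem{Ju09} N.~Juillet, Geometric inequalities and generalized Ricci bounds
in the Heisenberg group, \emph{Int. Math. Res. Not.} (2009).

\bibitem{Ju21} N.~Juillet, Sub-Riemannian structures do not satisfy Riemannian
Brunn--Minkowski inequalities, \emph{Rev. Mat. Iberoam.} 37 (2021).

\bibitem{LD} E.~Le Donne, Metric spaces with unique tangents, \emph{Ann. Acad.
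Sci. Fenn. Math.} 36 (2011).

\bibitem{LV} J.~Lott, C.~Villani, Ricci curvature for metric-measure spaces via
optimal transport, \emph{Ann. of Math.} 169 (2009).

\bibitem{MR1} M.~Magnabosco, T.~Rossi, Failure of the curvature-dimension
condition in sub-Finsler manifolds, arXiv preprint, 2023.

\bibitem{MR2} M.~Magnabosco, T.~Rossi, A review of the tangent space in
sub-Finsler geometry and applications to the failure of the CD condition, arXiv
preprint.

\bibitem{MR3} M.~Magnabosco, T.~Rossi, On the rectifiability of $\CD(K,N)$ and
$\mathrm{MCP}(K,N)$ spaces with unique tangents, arXiv preprint, 2025.

\bibitem{MN} A.~Mondino, A.~Naber, Structure theory of metric measure spaces
with lower Ricci curvature bounds, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{MW} A.~Mondino, G.~Wei, On the universal cover and the fundamental
group of an $\mathrm{RCD}^*(K,N)$-space, \emph{J. Reine Angew. Math.} 753
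(2019).

\bibitem{Oh09} S.~Ohta, Finsler interpolation inequalities, \emph{Calc. Var.
Partial Differential Equations} 36 (2009).

\bibitem{Oh15} S.~Ohta, Splitting theorems for Finsler manifolds of nonnegative
Ricci curvature, \emph{J. Reine Angew. Math.} 700 (2015).

\bibitem{Pa83} P.~Pansu, Croissance des boules et des g\'eod\'esiques ferm\'ees
dans les nilvari\'et\'es, \emph{Ergodic Theory Dynam. Systems} 3 (1983).

\bibitem{Pa89} P.~Pansu, M\'etriques de Carnot--Carath\'eodory et
quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.} 129
(1989).

\bibitem{Ra} T.~Rajala, Interpolated measures with bounded density in metric
spaces satisfying the curvature-dimension conditions of Sturm, \emph{J. Funct.
Anal.} 263 (2012).

\bibitem{RS} L.~Rizzi, G.~Stefani, Failure of curvature-dimension conditions on
sub-Riemannian manifolds via tangent isometries, \emph{J. Funct. Anal.} 285
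(2023).

\bibitem{Str} V.~Strassen, The existence of probability measures with given
marginals, \emph{Ann. Math. Statist.} 36 (1965).

\bibitem{St} K.-T.~Sturm, On the geometry of metric measure spaces I, II,
\emph{Acta Math.} 196 (2006).

\end{thebibliography}

\end{document}
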